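\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\divg}{div}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\sff}{\mathrm{II}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\mass}{\mathsf{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\binf}{\partial_\infty M}
\newcommand{\bint}{\partial_0 M}

\title[A converse to the black hole topology theorem]{A converse to the black hole topology theorem for the vacuum constraint equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
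By the theorem of Hawking, Galloway and Schoen, an outermost apparent horizon admits a metric of positive scalar curvature. We prove the converse in every dimension: a closed manifold which bounds and admits such a metric is the outermost apparent horizon of complete, asymptotically flat vacuum initial data. The topology of the interior and of the exterior can be prescribed as well. We obtain the corresponding classification for asymptotically hyperbolic data with constant mean curvature. The last part concerns time-symmetric data, for which we prove the converse for simply connected oriented boundaries of dimension at least five.
\end{abstract}

\maketitle

\noindent{\bf Keywords}: constraint equations, apparent horizons, black hole topology, asymptotically hyperbolic manifolds, prescribed scalar curvature, surgery.

\section{Introduction}

Two questions are addressed in this article: which manifolds are outermost apparent horizons of solutions of the vacuum constraint equations, and which of them occur when the data are time-symmetric. We answer the first completely and the second for simply connected oriented boundaries of dimension at least five.

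The conformal method yields many solutions whose inner boundary is marginally outer trapped. This was shown by Maxwell \cite{Maxwell} and Dain \cite{Dain} for asymptotically flat data and by Gicquaud \cite{Gicquaud} for asymptotically hyperbolic data. Such a boundary may, however, be enclosed by another marginally outer trapped hypersurface of different topology. The black hole is described by the \emph{outermost} one, the boundary of the trapped region (see Section \ref{secData}). When the cosmological constant is zero, the outermost horizon admits a metric of positive scalar curvature, by work of Hawking \cite{HE}, Galloway--Schoen \cite{GS} and Galloway \cite{Galloway}. Our main result is that there is no further restriction.

\begin{theorem}[Classification of trapped regions]\label{thmAF}
Let $X$ be the complement of a point in a closed connected manifold of dimension $n\geq3$. Let $\Omega\subset X$ be a nonempty compact domain with smooth boundary $\Sigma$. The following are equivalent.
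\begin{enumerate}
\item There is a smooth, complete, asymptotically flat solution $(g,K)$ of the vacuum constraint equations on $X$ whose trapped region is $\Omega$.
\item $X\setminus\Omega$ is connected and $\Sigma$ admits a metric of positive scalar curvature.
\end{enumerate}
When (2) holds, the data can be chosen to be a time-symmetric Schwarzschild slice outside a compact set, with $\Sigma$ strictly stable and with trapped surfaces just inside $\Sigma$. The induced metric on $\Sigma$ can be taken conformal to any given metric of positive scalar curvature.
\end{theorem}

Neither $\Omega$ nor $\Sigma$ has to be connected or orientable. Applying the theorem to the punctured double of a connected manifold with boundary $\Sigma$, we obtain:

\begin{cor}
A closed manifold of dimension at least two is the outermost apparent horizon of a complete vacuum initial data set with one asymptotically flat end if and only if it bounds a compact manifold and admits a metric of positive scalar curvature.
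\end{cor}

Earlier constructions produce particular families. Among them are unions of spheres \cite{CM}, the black ring $S^1\times S^2$ \cite{ER}, products of spheres (\cite{Schwartz}, see the comments in \cite{DL}), and the unit normal bundles of submanifolds of $\bR^n$ of codimension at least three, obtained by Dahl and Larsson \cite{DL}.

The construction behind Theorem \ref{thmAF} is first carried out for asymptotically hyperbolic data with constant mean curvature. We use the normalization of \cite{Gicquaud}, in which the mean curvature is $n\tau$ and the cosmological constant is $\Lambda=\frac12n(n-1)(\tau^2-1)$.

\begin{theorem}[Asymptotically hyperbolic data]\label{thmAH}
Let $\overline M$ be a compact connected manifold of dimension $n\ge3$ whose boundary is split into two nonempty unions of components $\bint$ and $\binf$. Fix a conformal class on each of them, and let $\tau\in(0,1]$. If $\tau=1$, assume that each component of $\bint$ has positive Yamabe constant. Then $M=\overline M\setminus\binf$ carries an asymptotically hyperbolic metric $g$ with $\scal_g=-n(n-1)$, inducing the given conformal classes, such that $\bint$ is strictly stable and is the outermost apparent horizon of the vacuum data $(g,\tau g)$.

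Conversely, if $\tau=1$ and $\bint$ is the outermost apparent horizon of vacuum data, then $\bint$ admits a metric of positive scalar curvature.
\end{theorem}

In \cite{Gicquaud} the conformal class of $g$ is prescribed on all of $M$, and the horizon is not shown to be outermost. The Yamabe condition appears there, in the same critical case, in the construction of a supersolution. Theorem \ref{thmAH} shows that it is the exact topological condition for an outermost horizon.

In both theorems the horizon lies in an expanding region, and a past horizon appears further out. For a general exterior this cannot be avoided. Indeed, for $n\le7$ and a connected strictly stable horizon, an asymptotically flat exterior free of both future and past horizons has a compactification of positive scalar curvature \cite{ADGP}.

The two kinds of horizon coincide when $K=0$. Dahl and Larsson \cite{DL} asked whether every bounding manifold of positive scalar curvature is the outermost horizon of an asymptotically flat metric with $\scal\geq0$. In the last part we prove:

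\begin{theorem}[Time-symmetric data]\label{thmTS}
Let $\Sigma$ be a closed connected manifold of dimension at least five. Assume one of the following:
\begin{enumerate}
\item[(a)] $\Sigma$ is simply connected, bounds a compact oriented manifold and admits a metric of positive scalar curvature;
\item[(b)] $\Sigma=\partial V$, where $V$ is compact and orientable and $(V,\Sigma)$ is $2$-connected.
\end{enumerate}
Then $\Sigma$ is the outermost apparent horizon of a complete scalar-flat manifold with one end, which is Schwarzschild outside a compact set. The horizon is totally geodesic and strictly stable, and no closed immersed minimal hypersurface meets its exterior.
\end{theorem}

Case (a) contains $\mathbb{CP}^{2j+1}$ for $j\geq1$ and all exotic spheres of dimension at least five that admit positive scalar curvature. Case (b) contains the boundary of a regular neighbourhood of any finite connected complex of codimension at least three in an orientable manifold. Such boundaries were shown to have positive scalar curvature by Carr \cite{Carr}. We do not settle the time-symmetric question for arbitrary fundamental groups or in lower dimensions.

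Each proof has two steps. We first construct data with matter, together with a barrier function which excludes trapped domains. We then replace the matter by oscillations of the metric which preserve the barrier (Theorem \ref{thmVac}). The equivalence between matter and high-frequency waves goes back to Burnett \cite{Burnett}. Decreasing the scalar curvature by $C^0$-small deformations is due to Lohkamp \cite{Lohkamp}, and Wan \cite{Wan} reaches a constant scalar curvature with Lipschitz bounds. Here we must also control mean curvatures, and we do so by aligning the oscillations with the barrier. We also use Corvino's gluing technique \cite{Corvino,CD,Delay}.

For Theorem \ref{thmTS} the barrier comes from a mean convex version of the surgery theorem of Gromov--Lawson \cite{GL} and Gajer \cite{Gajer}. It draws on the mean convex handles of Lawson--Michelsohn \cite{LM} and on the collars of Mantoulidis--Schoen \cite{MS}.

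\section{Preliminaries}

This section fixes the definitions, collects the explicit solutions that we need, and states a maximum principle. Throughout, $n=m+1\geq3$.

\subsection{Initial data and apparent horizons}\label{secData}

The vacuum constraint equations are
\[
\scal_g-|K|^2+(\tr K)^2=2\Lambda,\qquad \divg K-d(\tr K)=0 .
\]
We take $\Lambda=0$ except in Theorem \ref{thmAH}. A hypersurface $S$ with outward unit normal $\nu$ has mean curvature $H=\divg_S\nu$ and null expansions $\theta^\pm=\tr_SK\pm H$.

A \textbf{domain} is a compact submanifold of codimension zero with smooth boundary, not necessarily connected. It is \textbf{weakly trapped} if $\theta^+\leq0$ on its boundary. Suppose that $\theta^+=0$ on $\partial\Omega$ and that the domain $\Omega$ contains every weakly trapped domain. Then $\Omega$ is the \textbf{trapped region} and $\partial\Omega$ is the \textbf{outermost apparent horizon} (see \cite{AM}). The horizon is \textbf{strictly stable} if some outward variation of it has $\delta\theta^+>0$ everywhere. For a manifold $M$ with inner boundary $\bint$, we attach a collar behind $\bint$ to play the role of $\Omega$, and we impose $\theta^+\le0$ only in $M\setminus\bint$.

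We use the topology theorem in the following local form \cite{Galloway}. Suppose that $\Lambda=0$, that $\theta^+=0$ on a closed connected hypersurface $\Sigma$, and that no hypersurface homologous to $\Sigma$ in an outer collar has $\theta^+\leq0$. Then $\Sigma$ admits a metric of positive scalar curvature. This gives the last assertion of Theorem \ref{thmAH}. It also gives (1)$\Rightarrow$(2) in Theorem \ref{thmAF}, because adding a bounded component of $X\setminus\Omega$ to $\Omega$ would produce a larger weakly trapped domain.

\subsection{Warped products}\label{secWarp}

Let $h$ be a metric on a closed $m$-manifold with $\scal_h=m(m-1)c_h$, where $c_h\in\{-1,0,1\}$. By the solution of the Yamabe problem, every conformal class on a closed connected manifold contains such a metric. Let $g=ds^2+r(s)^2h$ and $w=r'/r$. The level sets of $s$ have $H=mw$, and
\begin{equation}\label{eqWarp}
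\scal_g+n(n-1)=m(\Theta-2w'),\qquad \Theta=\frac{(m-1)c_h}{r^2}+n(1-w^2).
\end{equation}
If $2w'=\Theta$, we call $g$ a \textbf{Kottler metric}. There is then a constant $\mass$ such that
\begin{equation}\label{eqKottler}
r'^2=F(r)+r^2,\qquad F(r)=c_h-2\mass r^{1-m}.
\end{equation}
If $r\to\infty$, the metric is asymptotically hyperbolic, with defining function $1/r$ and conformal infinity $[h]$.

For large $r$, the following two operations preserve $\scal_g\geq-n(n-1)$ and $w\geq0$.

\emph{Opening a cylinder.} Starting from $w=0$, solve $2w'=\chi(s)\Theta$, where $\chi$ rises from $0$ to $1$ on a short interval. This leads to a Kottler metric with $\mass>0$, whose initial value of $w>0$ is as small as we wish. By \eqref{eqKottler}, $r$ then increases to infinity.

\emph{Returning to a cylinder.} Starting from a Kottler metric with $w>0$, decrease $w$ rapidly until $w\leq\frac12$, and then monotonically to the constant $0$. The inequality $2w'\leq\Theta$ is respected, since $\Theta>0$ when $0\le w\leq\frac12$.

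Finally let $c_h=1$, and let $k(r)$ be any function with $F+k^2r^2>0$. Set
\begin{equation}\label{eqSlice}
g=\frac{dr^2}{F+k^2r^2}+r^2h,\qquad K=\frac{\partial_r(rk)\,dr^2}{F+k^2r^2}+kr^2h .
\end{equation}
These are vacuum data with $\Lambda=0$. Indeed, the momentum constraint says that the radial eigenvalue of $K$ is $\partial_r(rk)$, and both $-\scal_g$ and $(\tr K)^2-|K|^2$ equal $m(m-1)k^2+2mk\,\partial_r(rk)$. For $k=\pm1$ we recover the Kottler metric with $K=\pm g$. The level sets of $r$ have
\begin{equation}\label{eqTheta}
\theta^\pm=m\Big(k\pm\sqrt{k^2+F/r^2}\Big).
\end{equation}
In particular $\theta^+>0$ wherever $F>0$, for any choice of $k$.

\subsection{The barrier method}

Let $c\geq0$. A continuous function $f$, defined near a compact set $Y$, is a \textbf{$c$-barrier} on $Y$ if there are constants $C,\eta>0$ with the following property. Near each $x\in Y$ there is a smooth function $\varphi\leq f$ with $\varphi(x)=f(x)$ such that, at $x$,
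\begin{equation}\label{eqBarrier}
|d\varphi|+|\hess\varphi|\leq C,\qquad \tr_P\hess\varphi+c\,|d\varphi|\geq\eta
\end{equation}
for every hyperplane $P\subset\ker d\varphi$. A $c$-barrier on an open set is a $c$-barrier on each of its compact subsets.

A smooth function without critical points is a $c$-barrier exactly when its level sets, oriented by its gradient, have $H>-c$. The maximum of two $c$-barriers is a $c$-barrier.

\begin{lemma}\label{lemMax}
Let $f$ be a $c$-barrier near $x$. Let $D\ni x$ be a domain whose boundary has $H\leq-c$ near $x$. Then $f|_D$ has no local maximum at $x$. If $c=0$, the same holds for the restriction of $f$ to an immersed minimal hypersurface.
\end{lemma}

\begin{proof}
Otherwise $\varphi|_D$ has a local maximum at $x$. If $x$ is interior to $D$, then $d\varphi=0$ and $\hess\varphi\leq0$, which contradicts \eqref{eqBarrier}. If $x\in\partial D$, then $\nabla\varphi=|d\varphi|\,\nu$. With $P=T_x\partial D$ we get
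\[
0\geq\Delta_{\partial D}\varphi=\tr_P\hess\varphi-H|d\varphi|\geq\eta ,
\]
again a contradiction. The same computation applies to a minimal hypersurface.
\end{proof}

\section{Solution of the prescribed scalar curvature equation in the presence of a barrier}

The next theorem removes the matter from a domain. It changes nothing outside the domain and preserves a given barrier.

\begin{theorem}\label{thmVac}
Let $W$ be a connected domain with nonempty boundary in a Riemannian manifold $(X,g)$, and let $\sigma\leq0$ be a constant. Assume that $\scal_g\geq\sigma$ on $W$, with equality near $\partial W$ but not everywhere. Assume also that no component of $\partial W$ is totally geodesic. Then there is a smooth metric $g'$ on $X$ with $g'=g$ outside $W$ and $\scal_{g'}=\sigma$ on $W$.

Suppose moreover that $f$ is a $c$-barrier for $g$ on $W$, and that $f$ is smooth without critical points on an open set $U$ of full measure in $W$. Then $g'$ can be chosen so that $f$ is a $c$-barrier for $g'$ on $W$.
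\end{theorem}

The proof uses two lemmas. The first introduces the oscillations.

\begin{lemma}\label{lemOsc}
Let $f$ be smooth without critical points on a ball, and let $q$ be a smooth function with compact support in the ball. There are metrics $g_\lambda$, equal to $g$ off the support of $q$, with the following properties as $\lambda\to\infty$.
\begin{enumerate}
\item $g_\lambda$ is bounded in $C^1$ and converges uniformly to $g$.
\item The level sets of $f$ have the same mean curvature for $g_\lambda$ as for $g$.
\item $\scal_{g_\lambda}$ is bounded and converges weakly to $\scal_g-q^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=|df|^{-1}$ and choose an orthonormal coframe $N\,df,\omega_1,\dots,\omega_m$. Define
\[
g_\lambda=N^2df^2+e^{2\psi}\omega_1^2+e^{-2\psi}\omega_2^2+\omega_3^2+\dots+\omega_m^2,\qquad
\psi=\lambda^{-1}Nq\sin(\lambda f).
\]
Property (1) is clear. The unit normal $\nu$ and the area element of the level sets are unchanged, which gives (2). Let $\gamma$ and $\sff$ be the two fundamental forms of the level sets. Then
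\[
\scal_g=\scal_\gamma-2N^{-1}\Delta_\gamma N-2\,\nu(H)-H^2-|\sff|^2 .
\]
All derivatives of $\psi$ along the level sets are $O(\lambda^{-1})$, and
\[
\sff_\lambda=\sff+q\cos(\lambda f)(\omega_1^2-\omega_2^2)+O(\lambda^{-1}).
\]
Therefore
\[
\scal_{g_\lambda}=\scal_g-2q\cos(\lambda f)(\sff_{11}-\sff_{22})-2q^2\cos^2(\lambda f)+O(\lambda^{-1}),
\]
and (3) follows.
\end{proof}

The second lemma is Corvino's localized deformation modulo the cokernel \cite{Corvino}. For this form, see \cite[Theorem 5.9 to Corollary 5.11]{CD} and \cite[Section 2.2]{Delay}.

\begin{lemma}\label{lemCorvino}
Let $(A,g)$ be compact with boundary and $\scal_g=\sigma$, and let $A_0$ be a compact subset of the interior of $A$. Let $\cK$ be the finite-dimensional kernel of the adjoint linearization
\[
D\scal_g^*V=\hess V-(\Delta V)g-V\ric .
\]
There are a bounded function $\zeta$, positive in the interior of $A$, an integer $l$ and a constant $C$ with the following property. Let $\hat g$ be a smooth metric close to $g$ in $C^l$, with $\scal_{\hat g}=\sigma$ outside $A_0$. Then there is a smooth symmetric tensor $T$, vanishing to infinite order on $\partial A$ and depending continuously on $\hat g$, such that
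\[
\scal_{\hat g+T}-\sigma\in\zeta\cK,\qquad \|T\|_{C^2}\leq C\|\hat g-g\|_{C^l}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmVac}]
If no barrier is given, we take a Morse function for $f$ and omit Step 5. Put
\[
\kappa=\frac4{n-2},\qquad a_n=\frac{4(n-1)}{n-2},\qquad L=-a_n\Delta-\kappa\sigma .
\]
Since $\sigma\leq0$, the operator $L$ has an inverse $L^{-1}$ on $W$ with zero Dirichlet data. Fix a closed collar $A\subset W$ of $\partial W$ such that $\scal_g=\sigma$ near $A$. Let $\mathcal O\subset W$ be the open set where $\scal_g>\sigma$.

\smallskip
\emph{Step 1: parameters for the cokernel.} Let $V\in\cK$. Taking the trace of its equation gives $LV=0$ and $\hess V=V(\ric-\sigma g/m)$. So $V$ and $dV$ have no common zero on a component of $A$ where $V\not\equiv0$, and the zero set of $V$ in that component is totally geodesic. Hence $V|_{\partial W}\not\equiv0$ if $V\neq0$.

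Let $\widetilde V$ solve $L\widetilde V=0$ on $W$ with $\widetilde V=V$ on $\partial W$. By unique continuation, the map $V\mapsto\widetilde V|_{\mathcal O}$ is injective. Given a basis $(V_i)$ of $\cK$, we can therefore choose $e_j\in C_c^\infty(\mathcal O)$ with
\[
\int_W\widetilde V_i\,e_j=\delta_{ij}.
\]
Put $e_\mu=\sum_j\mu_je_j$ for $|\mu|\leq\rho$. We take $\rho$ so small that $\scal_g-\sigma-e_\mu>0$ on $\mathcal O$. The constants in the terms $O(\rho)$ and $O(\rho^2)$ below do not depend on $\mu$, nor on the choices of $\chi$ and $\lambda$ that follow.

\smallskip
\emph{Step 2: oscillations.} By Vitali's covering theorem there is a smooth function $0\leq\chi\leq1$, with compact support $Z$ in a finite union of disjoint balls of $\mathcal O\cap U$, such that
\[
e'_\mu=(1-\chi^2)(\scal_g-\sigma-e_\mu)\quad\text{satisfies}\quad\|e'_\mu\|_{L^{2n}(W)}\leq\rho^2 .
\]
Apply Lemma \ref{lemOsc} in each ball with $q=\chi(\scal_g-\sigma-e_\mu)^{1/2}$. The resulting metrics $g_\lambda$ depend smoothly on $\mu$, and $\scal_{g_\lambda}-\sigma$ converges weakly to $e_\mu+e'_\mu$, uniformly in $\mu$.

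\smallskip
\emph{Step 3: conformal correction.} Let $L_\lambda$ be the operator $L$ formed with $g_\lambda$. Define operators on $C^1(W)$ by
\[
B_\lambda u=L_\lambda^{-1}\big[(\scal_{g_\lambda}-\sigma)u\big],\qquad Bu=L^{-1}\big[(e_\mu+e'_\mu)u\big].
\]
Then $\|B\|=O(\rho)$. We claim that $B_\lambda\to B$ and $L_\lambda^{-1}\to L^{-1}$ in the operator norm of $C^1(W)$, uniformly in $\mu$.

To see this, take sequences $\lambda_j\to\infty$, $|\mu^{(j)}|\le\rho$ and $\|u_j\|_{C^1}\leq1$. After passing to a subsequence, $\mu^{(j)}\to\mu$ and $u_j\to u$ uniformly. The metrics are uniformly Lipschitz, so the maximum principle and the $W^{2,2n}$ estimate bound $B_{\lambda_j}u_j$ in $W^{2,2n}$. A further subsequence converges in $C^1$. Passing to the limit in the weak form of the equation identifies the limit as $Bu$, which is also the limit of $Bu_j$. The argument for $L_\lambda^{-1}$ is the same, and the claim follows.

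Fix $\lambda$ so large that both differences have norm at most $\rho^2$ and that $|g_\lambda-g|\le\rho$. Let $v$ vanish on $\partial W$. The metric $(1+v)^\kappa g_\lambda$ has scalar curvature $\sigma$ if and only if
\[
v=-B_\lambda(1+v)+\sigma L_\lambda^{-1}\big[(1+v)^{\kappa+1}-1-(\kappa+1)v\big].
\]
For small $\rho$, the right side is a contraction of a ball of radius $O(\rho)$ in $C^1(W)$. Its fixed point is smooth, depends continuously on $\mu$, and satisfies
\begin{equation}\label{eqv}
v=-L^{-1}e_\mu+O(\rho^2)\quad\text{in }C^1(W).
\end{equation}
Near $A$ we have $g_\lambda=g$ and $\scal_g=\sigma$. So $Lv=O(\rho^2)$ there, and elliptic regularity gives $v=O(\rho)$ in $C^l(A)$.

\smallskip
\emph{Step 4: gluing.} Fix a cutoff function $\xi$ which vanishes near $\partial W$ and equals $1$ near the closure of $W\setminus A$. Apply Lemma \ref{lemCorvino} on $A$ to $\hat g=(1+\xi v)^\kappa g_\lambda$, and put $g'=\hat g+T$. This metric extends smoothly by $g$ outside $W$, and $\scal_{g'}=\sigma$ on $W\setminus A$.

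On $A$ we have $D\scal_g(\kappa ug)=Lu$ for every function $u$, and $\int_AV_i\,D\scal_g(T)=0$. Hence
\begin{align*}
I_i(\mu):=\int_AV_i\,(\scal_{g'}-\sigma)
&=\int_AV_i\,L(\xi v)+O(\rho^2)\\
&=-\int_AV_i\,L\big((1-\xi)v\big)+O(\rho^2)\\
&=a_n\int_{\partial W}V_i\,\partial_\nu v+O(\rho^2)\\
&=\int_W\widetilde V_i\,e_\mu+O(\rho^2)=\mu_i+O(\rho^2).
\end{align*}
All integrals are taken with respect to $g$. The third line is Green's formula on $A$. The fourth follows from \eqref{eqv} and Green's formula on $W$.

For small $\rho$, the continuous map $\mu\mapsto\mu-I(\mu)$ sends the ball $|\mu|\leq\rho$ into itself. By Brouwer's theorem, $I(\mu)=0$ for some $\mu$. For this value, $\scal_{g'}-\sigma=\zeta V$ with $V\in\cK$ and $\int_A\zeta V^2=0$. Thus $\scal_{g'}=\sigma$ on $W$.

\smallskip
\emph{Step 5: the barrier.} On $W\setminus Z$ we have $g'-g=O(\rho)$ in $C^1$. So for small $\rho$ the same functions $\varphi$ satisfy \eqref{eqBarrier} there for $g'$, with constants $2C$ and $\eta/2$.

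At a point of $Z\subset U$ we have $df=d\varphi$ and $\hess f\geq\hess\varphi$. The level sets of $f$ therefore have $H\geq-c+\eta/C$ for $g$, and by Lemma \ref{lemOsc} also for $g_\lambda$. For $g'$ their mean curvature is
\[
(1+v)^{-\kappa/2}\Big(H+\frac{a_n}2\,\frac{\partial_\nu v}{1+v}\Big).
\]
This exceeds $-c$ when $\rho$ is small. On the compact set $Z$ we may therefore take $\varphi=f$.
\end{proof}

\section{Construction of solutions of the constraint equations with outermost apparent horizons}

For $K=\tau g$, a domain is weakly trapped when its boundary has $H\leq-m\tau$. In an almost flat region, a large ball cannot touch such a domain from outside. This observation provides a barrier on a manifold of arbitrary topology.

\subsection{Construction of a barrier}

Let $E$ be a compact connected $n$-manifold with $\partial E=\Sigma\sqcup S$, both parts nonempty. Let $g_0$ be a metric on $E$ which is a product near the boundary. Let $E_R$ be $(E,R^2g_0)$ with the cylinders $\Sigma\times(-\infty,0]$ and $S\times[0,\infty)$ attached, and let $s$ be the arclength coordinate on these cylinders.

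\begin{lemma}\label{lemBulk}
Let $c>0$. For all sufficiently large $R$, the manifold $E_R$ has $\scal>-n(n-1)$ and carries a $c$-barrier $f$ with the following properties, for some constant $\delta>0$.
\begin{enumerate}
\item $f$ is smooth without critical points on an open set of full measure.
\item $f=s$ on $S\times[0,\infty)$, and $f\geq-\delta$ on $E$.
\item $f\geq s/2-\delta-1$ on $\Sigma\times(-\infty,0]$, with equality for $s\leq-2\delta-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $R\to\infty$, the curvature of $E_R$ tends to zero and its injectivity radius tends to infinity. Put $\ell=2m/c$. For large $R$, all geodesic spheres of radius $\ell$ are smooth, with bounded second fundamental form and $H\leq3c/4$. Also, the product collar of $S$ is wider than $\ell$.

Let $d$ be the signed distance to $S$, positive on the side of $E$. Where $d\leq\ell$, it is smooth with totally geodesic level sets. If $d(x)>\ell$, let $y$ be the point at distance $\ell$ from $x$ on a shortest geodesic from $x$ to $S$. The function
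\[
\varphi=-d(y)-\operatorname{dist}(y,\cdot)
\]
lies below $-d$ and agrees with it at $x$. It satisfies \eqref{eqBarrier} with $\eta=c/4$. So $-d$ is a $c$-barrier. It is smooth off the cut locus of $S$, which is closed and has measure zero.

Let $\delta=\max_Ed$. On the cylinder over $\Sigma$ we have $|s|\leq d\leq|s|+\delta$. Put $f=\max(-d,\ s/2-\delta-1)$ on this cylinder, and $f=-d$ elsewhere. The first entry of the maximum is the larger for $s>-2$, and the second for $s<-2\delta-2$. Hence $f$ is a $c$-barrier satisfying (2) and (3). The gradients of the two entries have different lengths. So off the cut locus the entries agree only along a hypersurface, and (1) follows.
\end{proof}

\subsection{Asymptotically hyperbolic data}

\begin{proof}[Proof of Theorem \ref{thmAH}]
Take $E=\overline M$, $\Sigma=\bint$, $S=\binf$ and $c=m\tau$. Choose $g_0$ so that on each boundary component it induces a metric $h$ in the given conformal class, normalized as in Section \ref{secWarp}. On each component of $\Sigma$ we have $\tau<1$ or $c_h=1$. We can therefore choose $R$ in Lemma \ref{lemBulk} so large that, for these components, $\Theta>0$ whenever $r\geq R$ and $0\leq w\leq\tau$.

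Open the cylinders over $S$. This produces asymptotically hyperbolic Kottler ends with the required conformal infinity, whose level sets have $H\geq0$.

Beyond $s=-2\delta-2$, open each cylinder over $\Sigma$ in the direction of \emph{decreasing} $s$, and measure $w$ in that direction. At the start of the Kottler part we have $w<\tau$. By \eqref{eqKottler},
\[
w^2=1+c_hr^{-2}-2\mass r^{-n}.
\]
Since $\tau<1$ or $c_h=1$, the function $w$ reaches the value $\tau$. We end the manifold where this first happens. By adjusting the lengths of the cylinders, we make it happen at the same value of $s$ on all components.

The result is a metric on $M$ with $\scal\geq-n(n-1)$. In these collars, the mean curvature in the direction of increasing $s$ is $-mw$. It equals $-m\tau$ on $\bint$, where its $s$-derivative is $m\Theta/2>0$, and it is larger than $-m\tau$ elsewhere. Keep the same affine expressions in $s$ for $f$ in the ends and in the collars. Then $f$ is an $m\tau$-barrier on $M\setminus\bint$, and it attains its minimum exactly on $\bint$.

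Let $W$ be a domain bounded by level sets in the interiors of the Kottler parts, one for each boundary component of $\overline M$. These level sets have $H\neq0$. Theorem \ref{thmVac}, with $\sigma=-n(n-1)$, gives a metric $g$ with $\scal_g=-n(n-1)$ for which $f$ is still a barrier. The metric is unchanged near $\bint$ and near infinity. So $(g,\tau g)$ solves the vacuum constraint equations, and $\bint$ has $\theta^+=0$ and is strictly stable.

If a weakly trapped domain $D$ met $M\setminus\bint$, the maximum of $f$ on $D\cap M$ would be attained off $\bint$. This contradicts Lemma \ref{lemMax}.
\end{proof}

\subsection{Asymptotically flat data}

\begin{proof}[Proof of Theorem \ref{thmAF}]
It remains to prove that (2) implies (1), with the additional properties. Choose $h$ in the given conformal class on $\Sigma$ with $c_h=1$ on every component. Cut off the end of $X$ along a sphere $S$ outside $\Omega$, and let $E$ be the connected region between $\Sigma$ and $S$. Let $g_0$ be a metric on $\Omega\cup E$ which is a product near $\Sigma$ and near $S$, inducing $h$ and the unit round metric.

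Scale $(\Omega,g_0)$ by a large factor, so that $\scal>-n(n-1)$, and open its boundary cylinder outwards. We obtain a Kottler collar with $\mass>0$ on which initially $w<1$, that is, $F<0$. Continue this collar past the zero $r_0$ of $F$, and then return to a cylinder of very large radius $R$. Attach to it the part of $E_R$ beyond $s=-2\delta-3$, with the barrier of Lemma \ref{lemBulk} for $c=m$. Finally, open the cylinder over $S$ into a Kottler end.

This defines a complete metric with $\scal\geq-n(n-1)$. We identify the manifold with $X$ in such a way that $\Sigma$ is the level set $r=r_0$ of the collar. Extend $f$ to $\Sigma$ and to the end as an affine function of arclength. It is an $m$-barrier on $X\setminus\Omega$, and on the closure of this set it attains its minimum exactly on $\Sigma$.

Fix $r_-<r_0<r_+$ inside the Kottler collar. Let $W_-$ be the domain enclosed by $r=r_-$. Let $W_+$ be the domain between $r=r_+$ and a sphere in the end beyond which $F>0$. Apply Theorem \ref{thmVac} to each component of $W_-$, and to $W_+$ with the barrier $f$. The scalar curvature is now $-n(n-1)$ everywhere. Put
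\[
K=-g\ \text{ on }W_-,\qquad K=g\ \text{ on }W_+ .
\]
On the two remaining regions use the data \eqref{eqSlice}, as follows.
\begin{itemize}
\item On $r_-\leq r\leq r_+$, take $k=-1$ until slightly beyond $r_0$, and $k=1$ near $r_+$.
\item On the end, take $k=1$ near $W_+$ and $k=0$ for large $r$.
\end{itemize}
In both cases $k$ varies only where $F>0$, so the data are well defined. They form a smooth, complete vacuum data set on $X$, which is a time-symmetric Schwarzschild slice near infinity.

By \eqref{eqTheta}, on $\Sigma$ we have $\theta^+=0$, $\partial_r\theta^+>0$ and $\theta^-<0$. So $\Sigma$ is strictly stable, and the level sets just inside it have $\theta^\pm<0$.

Suppose that a weakly trapped domain $D$ is not contained in $\Omega$. Then $f$ attains its maximum over $D\setminus\Omega$ at some point $x$. By Lemma \ref{lemMax}, $x$ is not in the interior of $W_+$. So $x$ lies on a level set of $r$ with $F>0$, which $D$ touches from inside. At $x$, the expansion $\theta^+$ of $\partial D$ is at least that of the level set, and the latter is positive. This contradiction shows that $\Omega$ is the trapped region.
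\end{proof}

\section{Construction of time-symmetric data}

When $K=0$ we need $0$-barriers, and Lemma \ref{lemBulk} is no longer available. We build them by surgery. We write psc for positive scalar curvature, and \emph{isotopic} for joined by a path of psc metrics.

\subsection{Mean convex bordisms}

Let $(\Sigma_0,h_0)$ and $(\Sigma_1,h_1)$ be closed psc manifolds of dimension $m$. We write $(\Sigma_0,h_0)\prec(\Sigma_1,h_1)$ if there are a compact psc bordism $(W,g)$ between them and a smooth function $f:W\to[0,1]$ with $f^{-1}(i)=\Sigma_i$ such that:
\begin{itemize}
\item near $\Sigma_i$ we have $g=c_i\,df^2+c_i'\,h_i$ with positive constants $c_i,c_i'$;
\item $\tr_P\hess f\geq0$ for every hyperplane $P\subset\ker df$, with strict inequality at the critical points of $f$.
\end{itemize}
This relation is transitive, since two such bordisms can be glued after rescaling. The Hessian of $f$ is nonzero at each critical point, so the critical set has measure zero. We call a connected manifold $\Sigma$ \textbf{admissible} if $(\Sigma,h)\prec(S^m,g_{S^m})$ for some $h$, where $g_{S^m}$ is the unit round metric.

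\begin{lemma}\label{lemCrit}
Let $f:W\to[0,1]$ be smooth with $f^{-1}(i)=\Sigma_i$, and let $\delta>0$. Let $g_\eps$ be metrics on $W$ which have the above product form on $\{f\leq\delta\}$ and on $\{f\geq1-\delta\}$. Assume that, as $\eps\to0$:
\begin{enumerate}
\item $\min\scal_{g_\eps}\to\infty$;
\item $|df|$ and $|\hess f|$ remain bounded;
\item $\tr_P\hess f>0$ for every hyperplane $P$ at each point where $|df|<\delta$.
\end{enumerate}
Then $(\Sigma_0,g_\eps|_{\Sigma_0})\prec(\Sigma_1,g_\eps|_{\Sigma_1})$ for small $\eps$.
\end{lemma}

\begin{proof}
Consider $e^{2\psi(f)}g_\eps$, where $\psi'\geq0$ vanishes near $0$ and $1$. For $P\subset\ker df$, the new value of $\tr_P\hess f$ is
\begin{equation}\label{eqConf}
e^{-2\psi}\big(\tr_P\hess f+m\psi'|df|^2\big).
\end{equation}
This is nonnegative on the two collars. By (2) and (3), it is positive elsewhere if $\psi'$ is a large constant on $[\delta,1-\delta]$, independent of $\eps$. The new scalar curvature is $e^{-2\psi}(\scal_{g_\eps}+O(1))$, which is positive for small $\eps$.
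\end{proof}

To check (3) we use that $\tr_P\hess f$ is at least the sum of all eigenvalues of $\hess f$ except the largest.

Let $h_t$ be an isotopy, constant near its ends. The lemma applies to $dt^2+\eps^2h_t$ with $f=t$, so $(\Sigma,h_0)\prec(\Sigma,h_1)$. Thus $\prec$ depends only on isotopy classes. The next proposition reduces Theorem \ref{thmTS} to a statement about admissibility.

\begin{prop}\label{propAdm}
Every admissible manifold satisfies the conclusion of Theorem \ref{thmTS}.
\end{prop}

\begin{proof}
The psc metrics in a conformal class are isotopic, so we may assume that $\scal_h=m(m-1)$. Let $(W,g,f)$ be a bordism from $(\Sigma,h)$ to the round sphere. It is connected, because $f$ has no interior local maximum. Replace $g$ by $e^{2\eps f}g$ with $\eps>0$ small. The metric is still psc, and by \eqref{eqConf} the function $f$ is now a $0$-barrier.

Near each boundary component the metric has the form $dr^2/F+r^2\bar h$, where $\bar h$ is $h$ or $g_{S^m}$ and $F\in(0,1)$ is constant. For any metric of this form, writing $F=1-2\mass(r)r^{1-m}$ gives
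\[
\scal=2m\,r^{-m}\,\mass'(r).
\]
Continue $\mass$ beyond both ends of $W$ as a nondecreasing function which quickly becomes a positive constant. Continue $f$ as an increasing function of $r$. On the side of the sphere we obtain a Schwarzschild end. On the side of $\Sigma$, as $r$ decreases, $F$ reaches a simple zero $r_0$. The level set $r=r_0$ is totally geodesic and strictly stable, and the metric extends smoothly across it by reflection.

On the reflected side, replace the Schwarzschild end by a ball, by continuing $r$ as a concave function of arclength with $|r'|\leq1$. We obtain a complete manifold $X$ with one end and $\scal\geq0$. The reflected side is a domain $\Omega$ with boundary $\Sigma$, and $f$ is a $0$-barrier on $X\setminus\Omega$ with its minimum on $\Sigma$.

Remove a thin scalar-flat neighbourhood of $\Sigma$ and a far part of the end. Apply Theorem \ref{thmVac}, with $\sigma=0$, to the two remaining domains, preserving the barrier on the outer one. Lemma \ref{lemMax} then shows that every weakly trapped domain and every closed immersed minimal hypersurface lies in $\Omega$.
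\end{proof}

\begin{lemma}[Bundles]\label{lemBundle}
Let $B$ be a bordism from $B_0$ to $S^j$ which admits a Morse function whose critical points have index at most $\dim B-2$. Let $E\to B$ be a bundle whose fibre is a closed psc manifold $(Y,\gamma)$ and whose structure group acts by isometries. Assume that it is trivial over $S^j$. Then $E|_{B_0}$ has a psc metric $h$ with
\[
(E|_{B_0},h)\prec(Y\times S^j,\gamma+g_{S^j}).
\]
\end{lemma}

\begin{proof}
Let $f$ be the Morse function. Choose a metric on $B$ of product form near the boundary and round on $S^j$, such that at each critical point every eigenvalue of $\hess f$ is $1$ or $-1/(2n)$. At least two of them equal $1$. Choose a connection which is of product form near $B_0$ and trivial near $S^j$. Let $g_\eps$ be the associated metric on $E$ with totally geodesic fibres $(Y,\eps^2\gamma)$. By O'Neill's formulas \cite[Chapter 9]{Besse}, $\scal_{g_\eps}=\eps^{-2}\scal_\gamma+O(1)$, and the Hessian of the lift of $f$ differs from the lift of $\hess f$ by $O(\eps)$. So Lemma \ref{lemCrit} applies.
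\end{proof}

\subsection{Construction of a handle}

A \textbf{cap} is a smooth odd function $b$ with $b'(0)=1$ and $b'''(0)<0$, which is concave and eventually constant on $[0,\infty)$. That constant is its radius. Caps form a convex set. For $q\geq2$, a cap defines a psc metric $\gamma_b=dr^2+b(r)^2g_{S^q}$ on the disc $D^{q+1}$.

Let $p\geq1$ and $q\geq2$, with $p+q+1=m$. For $(z,t)\in\bR^{p+1}\times\bR$ put
\[
\Phi=|z|^2-t^2,\qquad y=t|z|,\qquad Q=\{|\Phi|\leq1,\ |y|\leq1\}.
\]
Where $z\neq0$, we can use $(z/|z|,y,\Phi)$ as coordinates. Given $\ell>0$, choose a metric $g_Q$ on $Q$ which is invariant under $t\mapsto-t$ and equals:
\begin{itemize}
\item $|dz|^2+\ell^2dt^2$ near the origin;
\item $g_{S^p}+dy^2+d\Phi^2$ near $\{\Phi=1\}\cup\{|y|=1\}$;
\item $d\Phi^2+g_-$ near each of the two discs forming $\{\Phi=-1\}$, where $g_-$ is rotationally symmetric with concave warping function.
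\end{itemize}
Let $r$ be the distance to $\{t=0\}$. Fix a thin tubular neighbourhood $\{r<2r_*\}$ of this hypersurface. In it, $r=|y|$ near $\{\Phi=1\}$. By the reflection symmetry, $\Delta r$ and $\partial_r\Phi$ are $O(r)$ for $r>0$.

Let $u(r)$ be concave, equal to $r$ near $0$ and constant for $r\geq r_*$. Put
\[
b_\eps(r)=\eps\,G\big(u(r)/\eps\big),\qquad G(x)=x(1+x^2)^{-1/4}.
\]
On $[0,\infty)$, the function $G$ is increasing and concave. It satisfies $\frac12\leq xG'/G\leq1$ and $(1-G'^2)/G^2\geq C^{-1}(1+x)^{-1}$. It follows that $b=b_\eps$ is a cap whose radius $\delta_\eps$ tends to zero, and that
\begin{equation}\label{eqCap}
\inf\frac{1-b'^2}{b^2}\to\infty,\qquad 0\leq\beta:=\frac{rb'}{b}\leq1,\qquad \beta\geq\tfrac12\ \text{ where }u=r .
\end{equation}

The handle is
\[
\mathcal H=\{(z,x)\in\bR^{p+1}\times\bR^{q+1}:(z,|x|)\in Q\},
\]
with the smooth metric $g_\eps=g_Q+b_\eps(r)^2g_{S^q}$. Its scalar curvature is
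\begin{equation}\label{eqHandle}
\scal_{g_Q}-2q\,\frac{b''+b'\Delta r}{b}+q(q-1)\frac{1-b'^2}{b^2},
\end{equation}
which tends to infinity uniformly by \eqref{eqCap}. The Hessian of $\Phi$ is its Hessian on $Q$, together with the eigenvalue $\beta\,\partial_r\Phi/r$ along $S^q$. It is therefore bounded.

The norm $|d\Phi|$ does not depend on $\eps$ and vanishes only at the origin. On a fixed neighbourhood of the origin, the eigenvalues of $\hess\Phi$ are
\[
2\ \ (p+1\text{ times}),\qquad-2\ell^{-2},\qquad-2\beta\ell^{-2}\ \ (q\text{ times}),
\]
with $\frac12\leq\beta\leq1$. There, for every hyperplane $P$,
\[
\tr_P\hess\Phi\geq2p-2(q+1)\ell^{-2},\qquad \tr_P\hess(-\Phi)\geq q\ell^{-2}-2(p+1).
\]
So conditions (1)--(3) of Lemma \ref{lemCrit} hold on $\mathcal H$ for $f=(1+\Phi)/2$ if $\ell$ is large, and for $f=(1-\Phi)/2$ if $\ell$ is small.

Now let $\Sigma^\circ$ be a compact manifold with boundary $S^p\times S^q$. Suppose that it has metrics $h^\circ_\eps$ with $\min\scal\to\infty$, which are products near the boundary and induce $g_{S^p}+\delta_\eps^2g_{S^q}$ on it. Glue $(\Sigma^\circ\times[-1,1],\,h^\circ_\eps+d\Phi^2)$ to $\mathcal H$ along $\{y=1\}$. The result is a bordism with boundary components
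\begin{equation}\label{eqTrace}
\{\Phi=1\}=\Sigma^\circ\cup(S^p\times D^{q+1}),\qquad\{\Phi=-1\}=\Sigma^\circ\cup(D^{p+1}\times S^q).
\end{equation}
Lemma \ref{lemCrit} applies to it in either direction, according to the choice of $\ell$.

\begin{prop}[Surgery]\label{propSurg}
Let $\Sigma'$ be obtained from an admissible manifold $\Sigma$ by surgery on a sphere $S^p$ with $1\leq p\leq m-3$. Then $\Sigma'$ is admissible.
\end{prop}

\begin{proof}
Let $(\Sigma,h)\prec(S^m,g_{S^m})$. By the theorem of Gromov--Lawson, Gajer and Chernysh \cite[Theorem 1.2]{EF}, we may assume after an isotopy that $h=g_{S^p}+\gamma_b$ on the surgery tube, where $b$ is a cap of radius $1$.

Let $\Sigma^\circ$ be the complement of the tube. Let $h^\circ_\eps$ be $\delta_\eps^2h$, followed by a neck
\[
dr^2+a(r)^2g_{S^p}+\delta_\eps^2g_{S^q}
\]
along which $a$ increases from $\delta_\eps$ to $1$ with $|a'|,|a''|\leq\delta_\eps$. Then $\min\scal_{h^\circ_\eps}\to\infty$. With $f=(1+\Phi)/2$ we obtain $(\Sigma',h')\prec(\Sigma,h_\eps)$ for some $h'$, where $h_\eps=h_\eps^\circ\cup(g_{S^p}+\gamma_{b_\eps})$.

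For small $\eps$, the metric $h_\eps$ is isotopic to $\delta_\eps^2h$. First deform the radius of $S^p$ linearly to the constant $\delta_\eps$ on the neck and on the tube. Then deform $b_\eps$ linearly to the cap $\delta_\eps b(\cdot/\delta_\eps)$, and shorten the cylindrical part.
\end{proof}

The opposite direction provides the examples from which we start.

\begin{lemma}\label{lemProd}
Let $p\geq1$, and let $Y$ be a sphere of dimension at least three or $\HP^2$. There is a psc metric $\gamma$ on $Y$, round if $Y$ is a sphere, such that
\[
(Y\times S^p,\gamma+g_{S^p})\prec(S^m,g_{S^m}).
\]
\end{lemma}

\begin{proof}
Let first $Y=S^{q+1}$. Take $\Sigma^\circ=S^p\times D^{q+1}$ with the metric $g_{S^p}+\gamma_{b_\eps}$, and $f=(1-\Phi)/2$. The first manifold in \eqref{eqTrace} is the product of $S^p$ with two glued caps. Their warping function is concave, and deforming it linearly to a sine function gives an isotopy to a product of round metrics.

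The second manifold in \eqref{eqTrace} is $S^m$ with a metric $dr^2+a^2g_{S^p}+b^2g_{S^q}$, where $a$ and $b$ are concave, $0\leq a'\leq1$ and $-1\leq b'\leq0$. Its scalar curvature is
\[
-2p\frac{a''}a-2q\frac{b''}b+p(p-1)\frac{1-a'^2}{a^2}+q(q-1)\frac{1-b'^2}{b^2}-2pq\frac{a'b'}{ab}.
\]
Deform $(a,b)$ linearly to the warping functions of a round metric on the same interval. Every term stays nonnegative, and the first becomes positive. So this metric is isotopic to a round one.

For $Y=\HP^2$ take $q=7$ and the same $\Sigma^\circ$. In the handle, replace $b_\eps(r)^2g_{S^7}$ by the metric obtained from $\delta_\eps^2g_{S^7}$ by shrinking the Hopf fibres $S^3$ to radius $b_\eps(r)$. Nothing changes for $r\geq r_*$. At $r=0$ only the Hopf fibres collapse, so $D^8$ is replaced by the Hopf disc bundle over $S^4$.

The scalar curvature is now \eqref{eqHandle} with $q=3$, plus the positive term $48\delta_\eps^{-2}-12b_\eps^2\delta_\eps^{-4}$ \cite[Chapter 9]{Besse}. The Hessian of $\Phi$ has the eigenvalues found for $q=3$, and four more equal to zero. So Lemma \ref{lemCrit} still applies. The boundary $\{\Phi=1\}$ has become a Riemannian product $S^p\times\HP^2$, and the boundary $\{\Phi=-1\}$ is unchanged.
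\end{proof}

\subsection{Admissible manifolds}

\begin{lemma}\label{lemBord}
Let $m\geq5$, and let $W$ be a connected bordism between an admissible manifold $\Sigma_0$ and a connected manifold $\Sigma$. If $(W,\Sigma)$ is $2$-connected and $\pi_1\Sigma_0\to\pi_1W$ is onto, then $\Sigma$ is admissible.
\end{lemma}

\begin{proof}
Since $n\geq6$, the bordism is built on $\Sigma$ from handles of index at least three \cite{Wall}. Dually, it is built on $\Sigma_0$ from handles of index at most $n-3$. The $0$-handles can be cancelled. As $\pi_1\Sigma_0\to\pi_1W$ is onto, each $1$-handle is crossed exactly once by a loop which is null-homotopic in $W$. It can therefore be traded for a $3$-handle, as in \cite[Section 8]{Milnor}. All indices now lie between $2$ and $n-3$, and Proposition \ref{propSurg} applies to each handle.
\end{proof}

We need three facts about the spin bordism ring and the surjective ring homomorphism $\alpha:\Omega_*^{\mathrm{spin}}\to KO_*$ in nonnegative degrees.
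\begin{itemize}
\item The invariant $\alpha$ vanishes on psc manifolds \cite{Hitchin}.
\item Every class in $\ker\alpha$ is represented by an $\HP^2$-bundle over a closed spin manifold, whose structure group is the connected isometry group $\mathrm{PSp}(3)$ \cite{Stolz,KS}.
\item The kernel of $\Omega_*^{\mathrm{spin}}\to\Omega_*^{\mathrm{SO}}$ lies in degrees $8j+1$ and $8j+2$. It is the ideal generated by the nonbounding circle, a class of order two (\cite{ABP}, \cite[Chapter XI]{Stong}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmTS}]
By Proposition \ref{propAdm}, it suffices to show that $\Sigma$ is admissible.

\smallskip
\emph{Case (a).} If $\Sigma$ is not spin, an oriented bordism $W$ from $S^m$ to $\Sigma$ can be modified by surgery so that it is simply connected and $(W,\Sigma)$ is $2$-connected \cite{GL}. Lemma \ref{lemBord} then applies.

Let $\Sigma$ be spin. A spin bordism can be made $2$-connected by surgery, so it suffices to find one admissible manifold spin bordant to $\Sigma$. If $[\Sigma]=0$ we take the sphere. Otherwise $m=8j+1$ or $8j+2$ with $j\geq1$, and $[\Sigma]=[S^1\times Y]$ for some spin manifold $Y$.

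Multiplication by $\alpha(S^1)$ is reduction modulo two on $KO_{8j}=\mathbb Z$, and is injective on $KO_{8j+1}$. Since $\alpha(\Sigma)=0$, we can arrange that $\alpha(Y)=0$ by subtracting twice a class from $[Y]$. This does not change $[S^1\times Y]$. So we may take $Y$ to be an $\HP^2$-bundle over a spin manifold $B$ of dimension $m-9$.

If $j=1$, then $B$ consists of points or circles and the bundle is trivial. Hence $\Sigma$ is spin bordant to $\HP^2\times S^1$ or to $\HP^2\times S^1\times S^1$. The first is admissible by Lemma \ref{lemProd}. The conditions defining $\prec$ are preserved when a bordism is multiplied by a circle. Using Lemma \ref{lemProd} twice, we therefore get
\[
\HP^2\times S^1\times S^1\prec S^9\times S^1\prec S^{10}.
\]

If $j\geq2$, we can make $B$ connected and simply connected by surgeries over the simply connected space $B\mathrm{PSp}(3)$. Then $B\times D^2$ has a handle decomposition with one $0$-handle and no $1$-handles. Remove the $0$-handle and reverse the decomposition. We obtain a bordism from $B\times S^1$ to $S^{m-8}$ as in Lemma \ref{lemBundle}, so
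\[
Y\times S^1\prec\HP^2\times S^{m-8}.
\]
All products of a psc metric on $\HP^2$ with a round metric on $S^{m-8}$ are isotopic, as one sees by first shrinking the sphere. By Lemma \ref{lemProd}, $Y\times S^1$ is admissible.

\smallskip
\emph{Case (b).} Suppose that $\pi_1V$ has $j$ generators, and let $B$ be the connected sum of $j$ copies of $S^1\times S^2$. Attaching $j$ handles of index two turns $B$ into $S^3$. Lemmas \ref{lemBundle} and \ref{lemProd} give
\[
\Sigma_0:=B\times S^{m-3}\prec S^3\times S^{m-3}\prec S^m .
\]
Since $V$ is orientable, a regular neighbourhood of a wedge of circles generating $\pi_1V$ is the product of $D^{n-4}$ with a four-dimensional handlebody bounded by $B$. So $B\times D^{m-2}$ embeds in the interior of $V$, with $\pi_1B\to\pi_1V$ onto. Its complement $W$ is a bordism from $\Sigma_0$ to $\Sigma$.

By general position, $\pi_1W=\pi_1V$, and $\pi_2W=\pi_2V$ if $m\geq6$. If $m=5$, the map $\pi_2W\to\pi_2V$ is onto, and its kernel is generated as a $\pi_1$-module by a meridian sphere of $B$. We kill this kernel by surgery on a copy of that sphere in the interior of $W$. In both cases Lemma \ref{lemBord} applies, and $\Sigma$ is admissible.
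\end{proof}

\end{document}
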